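\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\one}{\mathbf{1}_+}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The hyperbolic cubic NLS: finite mass implies scattering]
{The hyperbolic cubic NLS in the plane:\\ finite mass implies scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

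\begin{abstract}
We prove that every solution of the cubic hyperbolic nonlinear Schr\"odinger equation on $\R^2$ with initial data in $L^2$
is global and scatters.  The nonlinearity may have either sign, and no smallness, symmetry, or additional regularity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the cubic hyperbolic (or nonelliptic) nonlinear Schr\"odinger equation in two space dimensions,
\begin{equation}\label{hnls0}
iu_t+(\partial_{x_1}^2-\partial_{x_2}^2)u=\pm|u|^2u,
\end{equation}
which describes the envelope of a train of gravity waves on deep water \cite{Z}.  In the null coordinates
$x=\frac12(x_1+x_2)$ and $y=\frac12(x_1-x_2)$, the spatial operator becomes $\Box:=\partial_x\partial_y$.  The substitution
$u\mapsto\bar u(t,x,-y)$ exchanges the two signs in \eqref{hnls0}.  It therefore suffices to treat
\begin{equation}\label{hnls}
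\begin{cases}
\ iu_t+\Box u=F(u):=|u|^2u\\
\ u(0)=u_0\in L^2(\R^2).
\end{cases}
\end{equation}

This equation has a two-parameter family of scaling symmetries,
\begin{equation}\label{scaling}
u(t,x,y)\mapsto(\lambda\mu)^{-\frac12}u\bigl(\tfrac t{\lambda\mu},\tfrac x\lambda,\tfrac y\mu\bigr),\qquad\lambda,\mu>0.
\end{equation}
All of them preserve the conserved \emph{mass} $M(u):=\|u(t)\|_2^2$, so the problem is mass-critical.  Regular solutions also
conserve the energy $\iint\operatorname{Re}(u_x\bar u_y)+\frac12|u|^4\,dx\,dy$, but this quantity is indefinite and controls no norm.

We work with the following class of solutions.

\begin{definition}[Solution]
Let $I$ be an interval.  A \emph{solution} with \emph{lifespan} $I$ is a function $u\in C(I;L^2(\R^2))$ that belongs to
$L^4(J\times\R^2)$ for every compact $J\subset I$ and satisfies
$$
u(t)=e^{i(t-t')\Box}u(t')-i\int_{t'}^te^{i(t-s)\Box}F(u(s))\,ds\quad\text{for all } t,t'\in I.
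$$
It has \emph{maximal lifespan} if it admits no proper extension, and it is \emph{global} if $I=\R$.  We write
$T_-:=\inf I$ and $T_+:=\sup I$.
\end{definition}

\begin{definition}[Blowup]
The \emph{scattering size} of $u$ on $J\subseteq I$ is $S_J(u):=\|u\|_{L^4(J\times\R^2)}^4$.  A solution
\emph{blows up forward in time} if $S_{[t,T_+)}(u)=\infty$ for some $t\in I$.  Backward blowup is defined likewise.
\end{definition}

The expected behaviour of large solutions is as follows; see the survey \cite{SW} for a discussion.

\begin{conjecture}\label{C:conj}
Every maximal-lifespan solution to \eqref{hnls} is global and has finite scattering size.
\end{conjecture}

We first recall what is known.  Ghidaglia and Saut \cite{GS1} developed the local and small data theory.  They also showed that
there are no localized travelling waves \cite{GS2}.  Rogers and Vargas \cite{RV} refined the Strichartz inequality for the saddle
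and deduced that mass must concentrate at a hypothetical blowup time.  Building on their estimate, Dodson, Marzuola, Pausader,
and Spirn \cite{DMPS} established a profile decomposition in $L^2$, which gives access to minimal counterexamples.  These last two
papers are the closest antecedents of ours.  In a different direction, Totz \cite{Totz} has proposed an approach to the global existence of regular
solutions through a modulation approximation.  It does not concern $L^2$ data or scattering, and we make no use of it.
To our knowledge, scattering for general large data was not known even in the Schwartz class.

The elliptic analogue, with $\Delta$ in place of $\Box$, is well understood.  Scattering holds for all masses in the defocusing
case and below the mass of the ground state in the focusing case.  This is due to Killip, Tao, and Visan \cite{KTV} for radial data
and to Dodson \cite{Dfoc,D2} in general.  Those proofs use the coercivity of the energy to exclude frequency cascades.  That is not
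available for \eqref{hnls}.  Moreover, \eqref{scaling} allows an enemy that has no elliptic counterpart, namely a solution that
collapses in one null direction while it spreads in the other.

Our starting point is the treatment of the energy-supercritical NLS by Killip and Visan \cite{KV}, which continues \cite{KV2}.
A minimal counterexample emits no radiation, so it can be recovered from its nonlinearity by integrating toward either end of its
lifespan.  By exploiting these `no-waste' Duhamel formulae in both time directions, they show that such a solution lies in much better
spaces than scaling predicts.  We apply this idea to \eqref{hnls}.  Here the future yields analyticity in one null variable and the
past yields analyticity in the other.  The gain is large enough that a unique continuation argument can take the place of
both the energy and the Morawetz inequality.

Our main result settles Conjecture~\ref{C:conj}.

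\begin{theorem}[Spacetime bounds]\label{T:main}
There is a non-decreasing function $C:[0,\infty)\to[0,\infty)$ with the following property.  For every $u_0\in L^2(\R^2)$, the
maximal-lifespan solution to \eqref{hnls} is global and
$$
S_\R(u)\leq C\bigl(M(u_0)\bigr).
$$
In particular, there exist $u_\pm\in L^2(\R^2)$ such that $\|u(t)-e^{it\Box}u_\pm\|_2\to0$ as $t\to\pm\infty$.
\end{theorem}

\begin{corollary}[Regular data]\label{C:Hs}
If $u_0\in H^s(\R^2)$ with $s\geq0$, then $\sup_{t\in\R}\|u(t)\|_{H^s}\leq C(s,M(u_0))\|u_0\|_{H^s}$, and $u$ scatters in $H^s$.
\end{corollary}

\subsection{Outline of the proof of Theorem~\ref{T:main}}

The proof is by contradiction.  Let $G$ be the group of unitary operators on $L^2(\R^2)$ of the form
\begin{equation}\label{g}
[gf](x,y)=(\lambda\mu)^{-\frac12}e^{i(\alpha+\xi_0x+\eta_0y)}f\bigl(\tfrac{x-x_0}\lambda,\tfrac{y-y_0}\mu\bigr),
\end{equation}
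where $\lambda,\mu>0$, $x_0,y_0,\xi_0,\eta_0\in\R$, and $\alpha\in\R/2\pi\Z$.  We express compactness modulo $G$ in discrete time.

\begin{definition}[Almost periodicity modulo symmetries]\label{D:ap}
A maximal-lifespan solution $u$ is \emph{almost periodic modulo symmetries} if there are an increasing sequence of times
$(t_n)_{n\in\Z}$ and elements $g_n\in G$ such that
\begin{itemize}
\item $S_{I_n}(u)$ is positive and independent of $n$, where $I_n:=[t_n,t_{n+1}]$;
\item the set $\{g_n^{-1}u(t_n):n\in\Z\}$ is precompact in $L^2(\R^2)$.
\end{itemize}
We call $(t_n,g_n)$ a \emph{frame} for $u$.  The scaling, translation, and frequency parameters of $g_n$ are denoted by
$\lambda_n,\mu_n$, by $x_n,y_n$, and by $\xi_n,\eta_n$.
\end{definition}

\begin{remark}\label{R:frames}
Such a solution is non-zero and blows up in both time directions, and $t_n\to T_\pm$ as $n\to\pm\infty$.  We obtain another frame
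by keeping only every $K$th time, or by replacing $g_n$ with $g_nh_n$, where $h_n$ stays in a compact subset of $G$.
\end{remark}

\begin{theorem}[Reduction to almost periodic solutions]\label{T:reduct}
If Theorem~\ref{T:main} is false, then \eqref{hnls} has a solution that is almost periodic modulo symmetries.
\end{theorem}

Reductions of this kind go back to Keraani \cite{Ker}, Kenig and Merle \cite{KM}, and Tao, Visan, and Zhang \cite{TVZ}.  Given
\cite{DMPS}, the argument is the standard one, and we claim no novelty for it.  It appears in Section~\ref{S:reduct}.

The next step uses a special feature of $\Box$.  After a Fourier transform in $y$ alone, the linear flow is transport in $x$.
A solution in a half-plane $\{x>a+bt\}$ can therefore be recovered from its values in that half-plane at an earlier and a later time:
waves that are leaving are traced into the past, and waves that are entering are traced into the future.  In Section~\ref{S:local} this
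gives a small data theory in half-planes, which holds however large the solution is elsewhere.  In Section~\ref{S:soliton} we slide a
half-plane across the solution to exclude soliton-like behaviour.  This leads to the following reduction, in the spirit of \cite{KTV,KV}.

\begin{theorem}[Two special scenarios for blowup]\label{T:enemies}
If Theorem~\ref{T:main} is false, then there is an almost periodic solution with a frame such that
\begin{equation}\label{cascade}
x_n=y_n=\xi_n=\eta_n=0,\qquad\lambda_{n+1}\geq2\lambda_n,\qquad\mu_{n+1}\leq\tfrac12\mu_n\qquad\text{for all } n\in\Z,
\end{equation}
and for which one of the following holds.
\begin{itemize}
\item[I.] (Finite-time blowup) $T_->-\infty$.
\item[II.] (Global cascade) $\displaystyle\inf_{n\in\Z}\frac{t_{n+k}-t_n}{\lambda_n\mu_n}\to\infty$ as $k\to\infty$.
\end{itemize}
\end{theorem}

In Section~\ref{S:analytic} we use the no-waste Duhamel formulae to show that solutions obeying \eqref{cascade} decay exponentially
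in both space and frequency.  In Section~\ref{S:small} we insert this information into the half-plane theory.  The radius of
analyticity in $x$ is very large at late times, and the tail of the solution at earlier times inherits it, up to a small error.
Smallness then propagates inward from spatial infinity.  In Sections~\ref{S:finite} and~\ref{S:global} we deduce that in either
scenario the solution vanishes on a half-plane, and hence everywhere.

Apart from standard harmonic and complex analysis, we import only the local theory (Theorem~\ref{T:local}) and the linear profile
decomposition (Lemma~\ref{L:profile}).

\section{Notation and useful lemmas}

\subsection{Some notation}
The inequality $X\lesssim Y$ means $X\leq CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$.  Once an almost periodic solution and a
frame have been fixed, constants may depend on them, unless they are called absolute.  We abbreviate the norm of $L^p(\R^2)$
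to $\|\cdot\|_p$.

The variables dual to $(x,y)$ are $(\xi,\eta)$, and all Fourier transforms are unitary.  Thus $e^{it\Box}$ has symbol
$e^{-it\xi\eta}$.  In terms of the partial Fourier transforms,
\begin{equation}\label{transport}
\begin{aligned}
\mathcal F_y[e^{it\Box}f](x,\eta)&=[\mathcal F_yf](x-t\eta,\eta),\\
\mathcal F_x[e^{it\Box}f](\xi,y)&=[\mathcal F_xf](\xi,y-t\xi).
\end{aligned}
\end{equation}
Let $P_{>N}$, $P_{\leq N}$, and $\Pi_\pm$ be the sharp Fourier projections to $\{|\xi|>N\}$, $\{|\xi|\leq N\}$, and $\{\pm\eta>0\}$.
By the M.~Riesz theorem, they are bounded on $L^p$ for $1<p<\infty$, uniformly in $N$.  We write $\one$ for the indicator function of
$\{x>0\}$.  For a solution $u$ we set
$$
m(t,r):=\|u(t)\|_{L^2(\{x>r\})},
$$
which is non-increasing in $r$.

\subsection{Strichartz estimates}
For a time interval $J$, let $X(J)$ and $U(J)$ be the spaces of $v\in C(J;L^2)$ for which the following norms are finite:
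\begin{align*}
\|v\|_{X(J)}&:=\|v\|_{L^\infty_tL^2}+\|v\|_{L^4(J\times\R^2)},\\
\|v\|_{U(J)}&:=\|v\|_{L^\infty_tL^2}+\|(i\partial_t+\Box)v\|_{L^{4/3}(J\times\R^2)}.
\end{align*}
The kernel of $e^{it\Box}$ has modulus $(2\pi|t|)^{-1}$.  The usual $TT^*$ argument therefore gives the Strichartz inequality
\begin{equation}\label{strichartz}
\|v\|_{X(J)}\lesssim\|v(t_0)\|_2+\|(i\partial_t+\Box)v\|_{L^{4/3}(J\times\R^2)},\qquad t_0\in J;
\end{equation}
see \cite{GS1}.  We also need an analogue of Bourgain's bilinear estimate \cite{B}.

\begin{lemma}[Bilinear Strichartz]\label{L:bilinear}
If $v=P_{\leq M}v$ and $w=P_{>N}w$, then
$$
\|vw\|_{L^2(J\times\R^2)}\lesssim(M/N)^{\frac12}\|v\|_{U(J)}\|w\|_{U(J)}.
$$
\end{lemma}

\begin{proof}
For $M\geq N/2$, this follows from \eqref{strichartz} and H\"older's inequality.  Let $M<N/2$, and suppose first that
$v=e^{it\Box}f$ and $w=e^{it\Box}g$.  We apply Plancherel in $x$, then \eqref{transport}, and then Cauchy--Schwarz in the frequency
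of $v$.  This gives
$$
\|vw\|_{L^2}^2\lesssim M\int|\mathcal F_xf(\xi,y-t\xi)|^2\,|\mathcal F_xg(\xi',y-t\xi')|^2\,dt\,dy\,d\xi\,d\xi'.
$$
The map $(t,y)\mapsto(y-t\xi,y-t\xi')$ has Jacobian $|\xi-\xi'|\geq N/2$, which proves the claim for free solutions.

In general we may take $J$ compact.  For a fixed free solution $w$, the free estimate and \eqref{strichartz} show that
$H\mapsto w(t)\int_Je^{i(t-s)\Box}P_{\leq M}H(s)\,ds$ maps $L^{4/3}$ to $L^2$ with norm $O((M/N)^{1/2}\|g\|_2)$.  Since $\frac43<2$, the
Christ--Kiselev lemma \cite{CK} gives the same bound when the integral is restricted to $s<t$.  This proves the claim for general $v$
and free $w$.  We conclude by fixing $v$ and repeating the argument for $w$.
\end{proof}

\subsection{Concentration compactness}
With $g$ as in \eqref{g}, define
$$
[T_gu](t,x,y):=(\lambda\mu)^{-\frac12}e^{i(\alpha+\xi_0x+\eta_0y-\xi_0\eta_0t)}
u\bigl(\tfrac t{\lambda\mu},\tfrac{x-x_0-\eta_0t}\lambda,\tfrac{y-y_0-\xi_0t}\mu\bigr).
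$$
The map $T_g$ sends solutions to solutions, sends the initial data $f$ to $gf$, and preserves mass and scattering size.  The
equation is also invariant under the reflections
\begin{equation}\label{reflections}
u\mapsto u(t,-x,-y),\qquad u\mapsto u(t,y,x),\qquad u\mapsto\bar u(-t,x,y).
\end{equation}
In particular, if $u$ is almost periodic and obeys \eqref{cascade}, then the same is true of
\begin{equation}\label{star}
u^*(t,x,y):=\bar u(-t,y,x),\quad\text{with}\quad t_n^*=-t_{-n},\quad\lambda_n^*=\mu_{-n},\quad\mu_n^*=\lambda_{-n}.
\end{equation}

Let $G'$ be the group of operators $\gamma=ge^{is\Box}$ with $g\in G$ and $s\in\R$, and put $T_\gamma u:=T_g[u(\cdot+s)]$.  A
sequence in $G$ or $G'$ \emph{diverges} if its parameters leave every compact set.  A divergent sequence in $G$ tends to zero in the
weak operator topology.  Consequently, for compact sets $\cK,\cK'\subset L^2\setminus\{0\}$,
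\begin{equation}\label{proper}
\{g\in G:g\cK\cap\cK'\neq\emptyset\}\quad\text{is compact.}
\end{equation}

The next result is the mass-critical profile decomposition of \cite{DMPS}, written in our coordinates.  It rests on the refined
Strichartz inequality of \cite{RV}.

\begin{lemma}[Linear profile decomposition, \cite{DMPS}]\label{L:profile}
Every bounded sequence in $L^2(\R^2)$ has a subsequence $f_n$ for which there are $\phi^j\in L^2$ (possibly zero) and
$\gamma_n^j\in G'$ with the following properties.  The sequence $(\gamma_n^j)^{-1}\gamma_n^k$ diverges whenever $j\neq k$, and the
remainders $w_n^J:=f_n-\sum_{j\leq J}\gamma_n^j\phi^j$ obey
\begin{gather*}
\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Box}w_n^J\|_{L^4(\R^3)}=0,\\
\lim_{n\to\infty}\Bigl[M(f_n)-\sum_{j\leq J}M(\phi^j)-M(w_n^J)\Bigr]=0\quad\text{for each } J.
\end{gather*}
\end{lemma}

\subsection{Power series and iteration}
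We will twice use the analytic dependence of small fixed points on a parameter.

\begin{lemma}[Analytic fixed points]\label{L:fixed}
Let $Y$ be a Banach space, and let $\cT:Y^3\to Y$ be $\R$-trilinear with norm at most $C_*\geq1$.  Put
$\delta_*:=(24C_*)^{-1/2}$.
\begin{itemize}
\item[(i)] If $v=w+\cT(v,v,v)$ and $v'=w'+\cT(v',v',v')$, and if $\|v\|,\|v'\|\leq2\delta_*$, then $\|v-v'\|\leq2\|w-w'\|$.
\item[(ii)] Let $w(h)=\sum_{k\geq0}w_kh^k$ with $\sum\|w_k\|\rho^k\leq\delta_*$.  Then there is a series $v(h)=\sum_{k\geq0}v_kh^k$
with $\sum\|v_k\|\rho^k\leq2\delta_*$ that solves $v=w+\cT(v,v,v)$ for every real $h\in[-\rho,\rho]$.
\end{itemize}
\end{lemma}

\begin{proof}
On the ball of radius $2\delta_*$, the map $v\mapsto\cT(v,v,v)$ has Lipschitz constant at most $12C_*\delta_*^2=\frac12$.  This gives
(i).  Through the Cauchy product, $\cT$ also acts on the Banach space of series with norm $\sum\|v_k\|\rho^k$, and it has the same
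bound there.  The contraction mapping principle in that space gives (ii).
\end{proof}

\begin{lemma}[Iteration]\label{L:iteration}
Let $0<\theta<1$ and $\Lambda:=2/\theta$.  Suppose that $\varphi\geq0$ obeys $\varphi(r)\leq Ce^{-cr}$ and
$\varphi(r)\leq C\varphi(\Lambda r)^\theta$ for all $r\geq r_0$, where $c,r_0>0$.  Then $\varphi(r)=0$ for all $r\geq r_0$.
\end{lemma}

\begin{proof}
We may assume $C\geq1$.  After $k$ iterations,
$$
\varphi(r)\leq C^{\frac1{1-\theta}}\varphi(\Lambda^kr)^{\theta^k}\leq C^{1+\frac1{1-\theta}}e^{-c2^kr}.
$$
Now let $k\to\infty$.
\end{proof}

\section{Local well-posedness}\label{S:local}

The following facts use only \eqref{strichartz} and H\"older's inequality, so their proofs are the same as for the elliptic equation.
See \cite{GS1}, and also \cite{CW,TVZ}.

\begin{theorem}[Local theory]\label{T:local}
Each $u_0\in L^2(\R^2)$ gives rise to a unique maximal-lifespan solution.  Its lifespan is open and its mass is conserved.
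Moreover, the following hold in both time directions.
\begin{itemize}
\item (Scattering) If $u$ does not blow up forward in time, then $T_+=\infty$ and $e^{-it\Box}u(t)$ converges in $L^2$ as
$t\to\infty$.  Every element of $L^2$ is such a limit for some solution defined near $+\infty$.
\item (Small data) If $M(u)$ is sufficiently small, then $S_\R(u)\lesssim M(u)^2$.
\item (Stability) Given $L,\eps>0$, there is $\delta>0$ as follows.  Let $\tilde u\in C(J;L^2)$ with $0\in J$, and suppose that
$S_J(\tilde u)\leq L$ and
$$
\|u_0-\tilde u(0)\|_2+\|(i\partial_t+\Box)\tilde u-F(\tilde u)\|_{L^{4/3}(J\times\R^2)}\leq\delta.
$$
Then $u$ exists on $J$ and $\|u-\tilde u\|_{X(J)}\leq\eps$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{C:Hs}, assuming Theorem~\ref{T:main}]
Split $\R$ into a number of intervals depending only on $s$ and $M(u_0)$, on each of which $u$ is small in $L^4$.  On each interval,
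apply \eqref{strichartz} together with the product rule
$\|\langle\nabla\rangle^sF(u)\|_{L^{4/3}}\lesssim\|u\|_{L^4}^2\|\langle\nabla\rangle^su\|_{L^4}$.  This yields the stated bound and
shows that $\langle\nabla\rangle^sF(u)\in L^{4/3}(\R^3)$, which implies scattering in $H^s$.
\end{proof}

We now turn to the theory in half-planes.  It is related to the two-time estimates with exponential weights of Kenig, Ponce, and Vega
\cite{KPV} and of Ionescu and Kenig \cite{IK}.  Since the lines $\{x=\text{const}\}$ are characteristic for $\Box$, we can use a
sharp cutoff.

For an affine function $A(t)=a+bt$, define
$$
u_A(t,x,y):=e^{-iby}u(t,x+A(t),y).
$$
If $u$ is a solution, then so is $u_A$, and $\|\one u_A(t)\|_2=m(t,A(t))$.  On a compact interval $J=[s_1,s_2]$, define
\begin{gather*}
\cL_1f:=\one e^{i(t-s_1)\Box}\Pi_-f,\qquad\cL_2f:=\one e^{i(t-s_2)\Box}\Pi_+f,\\
\cT(v_1,v_2,v_3):=-i\one\int_{s_1}^te^{i(t-s)\Box}\Pi_-H(s)\,ds+i\one\int_t^{s_2}e^{i(t-s)\Box}\Pi_+H(s)\,ds,
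\end{gather*}
where $H:=v_1\bar v_2v_3$.  By \eqref{strichartz}, there is an absolute constant $C_0\geq1$ such that
\begin{equation}\label{C0}
\|\cL_jf\|_{X(J)}\leq C_0\|f\|_2,\qquad\|\cT(v_1,v_2,v_3)\|_{X(J)}\leq C_0\prod_{j=1}^3\|v_j\|_{L^4(J\times\R^2)}.
\end{equation}
We fix the absolute constants $\delta_0:=(24C_0)^{-1/2}$ and $\eps_0:=\delta_0/(3C_0)$.

\begin{proposition}[Small data in a half-plane]\label{P:half}
Let $u$ be a solution on $J=[s_1,s_2]$ and let $A$ be affine.  Then $v:=\one u_A$ satisfies
\begin{equation}\label{half duhamel}
v=\cL_1v(s_1)+\cL_2v(s_2)+\cT(v,v,v).
\end{equation}
If $m(s_j,A(s_j))\leq\eps$ for $j=1,2$ and some $0<\eps\leq\eps_0$, then $\|v\|_{X(J)}\leq3C_0\eps$.
\end{proposition}

\begin{proof}
If $x>0$ and $t\eta\leq0$, then $x-t\eta>0$.  Hence \eqref{transport} gives
$$
\one e^{it\Box}\Pi_-=\one e^{it\Box}\Pi_-\one\quad(t\geq0),\qquad
\one e^{it\Box}\Pi_+=\one e^{it\Box}\Pi_+\one\quad(t\leq0).
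$$
By density, these identities may also be used inside Duhamel integrals of $L^{4/3}$ functions.  Now write the Duhamel formula for
$\Pi_-u_A$ from time $s_1$ and the one for $\Pi_+u_A$ from time $s_2$.  Multiply both by $\one$ and add.  As $\one F(u_A)=F(v)$,
we obtain \eqref{half duhamel}.

For $r\geq0$, put $Z(r):=\|\one u_{A+r}\|_{L^4(J\times\R^2)}$.  This function is continuous and tends to zero as $r\to\infty$.  The
smallness hypothesis also holds for $A+r$, so \eqref{half duhamel} and \eqref{C0} give
$$
Z(r)\leq\|\one u_{A+r}\|_{X(J)}\leq2C_0\eps+C_0Z(r)^3.
$$
When $Z(r)\leq3C_0\eps\leq\delta_0$, the right-hand side is strictly less than $3C_0\eps$.  A continuity argument in $r$
completes the proof.
\end{proof}

By \eqref{reflections}, the same bound holds in the half-planes $\{x<A(t)\}$, and also with $y$ in place of $x$.

\section{Reduction to almost periodic solutions}\label{S:reduct}

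We follow \cite{TVZ}.  Let $L(M)$ be the supremum of the scattering sizes of all solutions with mass at most $M$, and let
$M_c:=\sup\{M:L(M)<\infty\}$.  By Theorem~\ref{T:local}, we have $M_c>0$, and Theorem~\ref{T:main} is equivalent to $M_c=\infty$.
Assume that $M_c<\infty$.

\begin{proposition}[Palais--Smale condition]\label{P:PS}
Let $u_n$ be maximal-lifespan solutions with $\limsup M(u_n)\leq M_c$.  Suppose that their scattering sizes on $\{t\geq0\}$ and on
$\{t\leq0\}$ both tend to infinity.  Then, along a subsequence, $g_n^{-1}u_n(0)$ converges in $L^2$ for some $g_n\in G$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:profile} to $u_n(0)$ and write $\gamma_n^j=g_n^je^{is_n^j\Box}$.  After passing to a subsequence and modifying
the profiles and remainders, we may assume that for each $j$ either $s_n^j\equiv0$ or $s_n^j\to\pm\infty$.  Let $v^j$ be the
maximal-lifespan solution with $\|v^j(s_n^j)-e^{is_n^j\Box}\phi^j\|_2\to0$, and put $v_n^j:=T_{\gamma_n^j}v^j$.

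Suppose that $M(\phi^j)<M_c$ for every $j$.  Then each $v^j$ is global with finite scattering size.  By the small data theory and
the decoupling of mass, $\sum_jS_\R(v^j)<\infty$.  We claim that
\begin{equation}\label{decouple}
\|v_n^jv_n^k\|_{L^2(\R^3)}\to0\quad\text{for } j\neq k.
\end{equation}
By invariance and density, it suffices to show that $\|\mathbf 1_Q\,T_{\gamma_n}\mathbf 1_Q\|_{L^2}\to0$ when $Q$ is a cube and
$\gamma_n$ diverges.  The square of this norm is $(\lambda\mu)^{-1}|Q\cap Q_n|$, where $\lambda,\mu$ are the scales of $\gamma_n$ and
$Q_n$ is a parallelepiped of volume $(\lambda\mu)^2|Q|$.  Passing to subsequences, we have three cases.  If $\lambda\mu$ tends to
$0$ or $\infty$, the claim is immediate.  If $\lambda\mu\sim1$ and $\min(\lambda,\mu)\to0$, the time slices of $Q\cap Q_n$ have area
$o(1)$.  If $\lambda\sim\mu\sim1$, then a translation or frequency parameter is unbounded, and the set of times at which $Q$ and $Q_n$
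meet has measure $o(1)$.  This proves \eqref{decouple}.

Let $\tilde u_n^J:=\sum_{j\leq J}v_n^j+e^{it\Box}w_n^J$.  By \eqref{decouple}, $\limsup_nS_\R(\tilde u_n^J)$ is bounded uniformly in
$J$.  By \eqref{decouple}, H\"older's inequality, and the smallness of $e^{it\Box}w_n^J$ in $L^4$,
$$
\lim_{J\to\infty}\limsup_{n\to\infty}\bigl\|(i\partial_t+\Box)\tilde u_n^J-F(\tilde u_n^J)\bigr\|_{L^{4/3}(\R^3)}=0.
$$
Also $\|\tilde u_n^J(0)-u_n(0)\|_2\to0$.  Stability then shows that $S_\R(u_n)$ is bounded for large $n$, contrary to hypothesis.

Hence one profile carries all the mass, and $u_n(0)=g_ne^{is_n\Box}\phi+o(1)$ in $L^2$.  If $s_n\to\pm\infty$, then
$e^{it\Box}u_n(0)$ tends to zero in $L^4(\{\pm t\geq0\})$.  Stability would then bound the scattering size of $u_n$ on this
half-line.  Therefore $s_n\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reduct}]
By the definition of $M_c$ and time translation, there is a sequence as in Proposition~\ref{P:PS}.  Let $u$ be the maximal-lifespan
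solution whose initial data is the resulting limit.  By stability, $u$ blows up in both time directions, and $M(u)=M_c$.  Choose
$t_n$ with $S_{I_n}(u)=1$.  Applying Proposition~\ref{P:PS} to time translates of $u$, we see that every sequence taken from
$\{u(t_n)\}$ has a subsequence that converges modulo $G$.

In particular, there are a finite set $E\subset L^2$ and elements $g_n\in G$ such that each $g_n^{-1}u(t_n)$ lies within
$\frac12\|u(0)\|_2$ of $E$.  Suppose that $h_n^{-1}u(t_n)\to\phi$ along some subsequence, where $h_n\in G$.  Then no further
subsequence of $g_n^{-1}h_n\phi$ tends weakly to zero.  Hence $g_n^{-1}h_n$ is bounded in $G$, and $g_n^{-1}u(t_n)$ has a convergent
subsequence.  Thus $(t_n,g_n)$ is a frame.
\end{proof}

We record the consequences of compactness that we will need.  Given a frame, let $v_n:=T_{g_n}^{-1}[u(t_n+\cdot)]$ be the normalized
solutions, and let $\tau_n:=|I_n|/(\lambda_n\mu_n)$.

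\begin{lemma}[Local constancy and limits]\label{L:frames}
Let $u$ be almost periodic modulo symmetries.
\begin{itemize}
\item[(i)] The set $\{v_n(t):n\in\Z,\ 0\leq t\leq\tau_n\}$ is precompact in $L^2$, and $\{\mathbf 1_{[0,\tau_n]}v_n:n\in\Z\}$ is
precompact in $L^4(\R^3)$.
\item[(ii)] Uniformly in $n$,
\begin{gather*}
|I_n|\sim\lambda_n\mu_n,\qquad\lambda_{n+1}\sim\lambda_n,\qquad\mu_{n+1}\sim\mu_n,\\
|\xi_{n+1}-\xi_n|\lesssim\lambda_n^{-1},\qquad|\eta_{n+1}-\eta_n|\lesssim\mu_n^{-1},\\
\bigl|x_{n+1}-x_n-\eta_n|I_n|\bigr|\lesssim\lambda_n,\qquad\bigl|y_{n+1}-y_n-\xi_n|I_n|\bigr|\lesssim\mu_n.
\end{gather*}
\item[(iii)] Every sequence of integers has a subsequence $n_k$ for which the limits
$$
t_j':=\lim_k\frac{t_{n_k+j}-t_{n_k}}{\lambda_{n_k}\mu_{n_k}},\qquad
\lambda_j':=\lim_k\frac{\lambda_{n_k+j}}{\lambda_{n_k}},\qquad
\mu_j':=\lim_k\frac{\mu_{n_k+j}}{\mu_{n_k}}
$$
exist for all $j\in\Z$ and are the times and scales of a frame for another almost periodic solution.
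\end{itemize}
\end{lemma}

\begin{proof}
Let $\cK$ be the closure of $\{v_n(0)\}$.  By stability, the solution with data $f\in\cK$ blows up in both time directions.  Its
scattering size on $[0,t]$ is continuous and strictly increasing in $t$, so it takes the value $S_{I_0}(u)$ at a unique time $\tau(f)$.
Again by stability, the solution depends continuously on $f$ in $X(J)$, for each compact subinterval $J$ of its lifespan.  In
particular, $\tau$ is continuous on $\cK$.  As $\tau_n=\tau(v_n(0))$, we obtain (i) and $\tau_n\sim1$.

The formula for $T_g$ shows that $u(t_{n+1})=\tilde g_nv_n(\tau_n)$.  Here $\tilde g_n$ has the same scales and frequencies as $g_n$,
and its translation parameters are $x_n+\eta_n|I_n|$ and $y_n+\xi_n|I_n|$.  We also have $u(t_{n+1})=g_{n+1}v_{n+1}(0)$.  By
\eqref{proper}, $\tilde g_n^{-1}g_{n+1}$ stays in a compact set, which gives the rest of (ii).

For (iii), pass to a subsequence along which $v_{n_k}(0)$ converges, and let $v$ be the solution with the limiting data.  As above,
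for each $j$ the rescaled times $t_j^k:=(t_{n_k+j}-t_{n_k})/(\lambda_{n_k}\mu_{n_k})$ converge to some $t_j'$ in the lifespan of $v$.
Moreover, $v_{n_k}(t_j^k)\to v(t_j')$ and $S_{[t_j',t_{j+1}']}(v)=S_{I_0}(u)$.  Now $v_{n_k}(t_j^k)\in g_j^k\cK$ for some
$g_j^k\in G$ with scales $\lambda_{n_k+j}/\lambda_{n_k}$ and $\mu_{n_k+j}/\mu_{n_k}$.  By \eqref{proper} and a diagonal argument, we
may assume that $g_j^k\to g_j'$ for every $j$.  Then $v(t_j')\in g_j'\cK$.
\end{proof}

\section{The soliton}\label{S:soliton}

In this section we show that neither scale can stay bounded above and below for long, and we deduce Theorem~\ref{T:enemies}.

\begin{proposition}[Absence of solitons]\label{P:soliton}
Let $u$ be almost periodic modulo symmetries.  There is $C_1\geq1$ such that for all integers $a\leq n\leq b$ with $a<b$,
\begin{equation}\label{convex}
\lambda_n\leq C_1\Bigl(\frac{t_b-t_n}{t_b-t_a}\lambda_a+\frac{t_n-t_a}{t_b-t_a}\lambda_b\Bigr).
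\end{equation}
Moreover, for every $\kappa>0$ there is an integer $K\geq1$ such that for all $a\in\Z$,
\begin{equation}\label{strict}
\min_{a\leq n\leq a+K}\lambda_n\leq\kappa\max(\lambda_a,\lambda_{a+K}).
\end{equation}
Both statements also hold for $\mu_n$.
\end{proposition}

\begin{proof}
By \eqref{reflections}, it suffices to treat $\lambda_n$.  Put $\eps:=\min\{\eps_0,\|u(t_0)\|_2/(30C_0)\}$.  By
Lemma~\ref{L:frames}(i), there are $R,\delta>0$ such that the following hold for every $n$ and every $t\in I_n$.
\begin{itemize}
\item[(a)] The $L^2$ norm of $u(t_n)$ on $\{|x-x_n|>R\lambda_n\}$ is at most $\eps$.
\item[(b)] The $L^2$ norm of $u(t)$ on any strip $\{r<x\leq r+\delta\lambda_n\}$ is at most $\eps/2$.
\item[(c)] Outside some rectangle of area $R\lambda_n\mu_n$, the $L^2$ norm of $u(t)$ is at most $\eps/4$.
\end{itemize}
Let $\bar x(t)$ and $\bar\lambda(t)$ be the affine functions that take the values $x_a,\lambda_a$ at $t_a$ and $x_b,\lambda_b$ at
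$t_b$.  By (a) and Proposition~\ref{P:half},
\begin{equation}\label{two sides}
\|u(t)\|_{L^2(\{\pm(x-\bar x(t))>R\bar\lambda(t)\})}\leq\tfrac1{10}\|u(t)\|_2\quad\text{for } t_a\leq t\leq t_b.
\end{equation}
Most of the mass of $u(t_n)$ thus lies in a strip of width $2R\bar\lambda(t_n)$.  By (b), this width exceeds $\delta\lambda_n$, which
proves \eqref{convex}.

We turn to \eqref{strict}.  Let $b=a+K$ and $L=\max(\lambda_a,\lambda_b)$, and suppose that $\lambda_n>\kappa L$ for all
$a\leq n\leq b$.  We will bound $K$ in terms of $\kappa$.  For $j\geq0$, define
$$
A_j(t):=\bar x(t)+(R-j\delta\kappa)L,
$$
and call $t\in[t_a,t_b]$ \emph{$j$-good} if $m(t,A_j(t))\leq\eps$.  By (a), the times $t_a$ and $t_b$ are $0$-good.

Let $s<s'$ be $j$-good.  Proposition~\ref{P:half} gives $S_{[s,s']}(\one u_{A_j})\leq1$.  Suppose that an interval
$I_n\subseteq[s,s']$ contains no $(j+1)$-good time.  By (b), $m(t,A_j(t))>\eps/2$ throughout $I_n$.  By (c) and H\"older's inequality,
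$$
\tfrac\eps4\leq(R\lambda_n\mu_n)^{\frac14}\|\one u_{A_j}(t)\|_4\quad\text{for all } t\in I_n.
$$
As $|I_n|\sim\lambda_n\mu_n$, this yields $S_{I_n}(\one u_{A_j})\gtrsim1$.  Hence there are at most $K_0$ such intervals, where
$K_0$ depends only on $u$ and its frame.  Consequently, if $[s,s']$ contains $p>2K_0+2$ of the intervals $I_n$, then there are two
$(j+1)$-good times with at least $p-2K_0-2$ of the intervals between them.

Let $j_*:=\lceil2R/(\delta\kappa)\rceil$.  If $K>(2K_0+2)j_*$, then by induction there is a $j_*$-good time $t$.  At this time, the
norm of $u(t)$ on $\{x>\bar x(t)-RL\}$ is at most $\eps$.  By \eqref{two sides}, its norm on the complement is at most
$\frac1{10}\|u(t)\|_2$.  This is impossible by the choice of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:enemies}]
We begin with the solution given by Theorem~\ref{T:reduct} and modify it in four steps.

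\emph{Step 1: monotone scales.}  Apply Proposition~\ref{P:soliton} with $\kappa=1/(2C_1^2)$.  By \eqref{strict}, there are $a\neq b$
with $\lambda_a\leq\kappa\lambda_b$.  Suppose that $a<b$.  For $k\geq b$, \eqref{convex} gives
$\lambda_b\leq C_1\max(\lambda_a,\lambda_k)$, and so $\lambda_k>\lambda_a$.  Using \eqref{convex} again, we get
$\lambda_j\leq C_1\lambda_k$ whenever $b\leq j\leq k$.  Combined with \eqref{strict}, this shows that for $j\geq b$,
$$
\lambda_j\leq C_1\min_{j\leq n\leq j+K}\lambda_n\leq C_1^2\kappa\,\lambda_{j+K}=\tfrac12\lambda_{j+K}.
$$
Take a limit as in Lemma~\ref{L:frames}(iii) with $n_k\to+\infty$, and keep every $K$th time.  We obtain a solution with
$\lambda_{n+1}\geq2\lambda_n$ for all $n\in\Z$.  If $a>b$, we reverse time first.

Now apply the same argument to $\mu_n$, this time without reversing time; when $a>b$, we take $n_k\to-\infty$.  The inequality for
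$\lambda_n$ survives both the limit and the thinning of the frame.  Thus, in addition, either $\mu_{n+1}\geq2\mu_n$ for all $n$, or
$\mu_{n+1}\leq\frac12\mu_n$ for all $n$.

\emph{Step 2: the scales move in opposite directions.}  Suppose that $\mu_{n+1}\geq2\mu_n$ for all $n$.  Summing
$|I_j|\sim\lambda_j\mu_j$ over $j<n$, we find that $T_-$ is finite and $t_n-T_-\lesssim\lambda_n\mu_n$.  Take $b=0$ and $a\to-\infty$
in \eqref{convex}.  For $n\leq0$, this gives
$$
\lambda_n\lesssim t_n-T_-\lesssim\lambda_n\mu_n,
$$
which is absurd because $\mu_n\to0$ as $n\to-\infty$.  Hence $\mu_{n+1}\leq\frac12\mu_n$.

\emph{Step 3: the dichotomy.}  The infimum in scenario II is non-decreasing in $k$.  If it does not tend to infinity, then there are
$C$ and $n_k$ with $t_{n_k+k}-t_{n_k}\leq C\lambda_{n_k}\mu_{n_k}$ for all $k$.  The limiting solution from
Lemma~\ref{L:frames}(iii) then has $t_j'\leq C$ for all $j$, so its lifespan is bounded above.  The reflection \eqref{star} turns it
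into a solution with $T_->-\infty$ whose scales obey the same inequalities.

\emph{Step 4: the centres.}  By Lemma~\ref{L:frames}(ii), $\xi_n$ converges as $n\to+\infty$ and $\eta_n$ converges as
$n\to-\infty$.  After a Galilei boost, both limits are zero.  Summing geometric series, we get $|\xi_n|\lesssim\lambda_n^{-1}$ and
$|\eta_n|\lesssim\mu_n^{-1}$.  The same lemma now gives $|x_{n+1}-x_n|\lesssim\lambda_n$ and $|y_{n+1}-y_n|\lesssim\mu_n$.  Hence
$x_n$ converges as $n\to-\infty$ and $y_n$ converges as $n\to+\infty$.  After a translation, $|x_n|\lesssim\lambda_n$ and
$|y_n|\lesssim\mu_n$.  By Remark~\ref{R:frames}, we may set all four parameters to zero.  This step does not change $t_n$,
$\lambda_n$, or $\mu_n$.
\end{proof}

\section{Analytic regularity}\label{S:analytic}

From now on, $u$ is an almost periodic solution that obeys \eqref{cascade}.  The goal of this section is the following result.

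\begin{theorem}[Analyticity and decay]\label{T:analytic}
There is $\sigma>0$ such that, uniformly in $n\in\Z$,
\begin{align}
\bigl\|e^{\sigma\lambda_n|\xi|}\hat u(t)\bigr\|_2+\bigl\|e^{\sigma\mu_n|\eta|}\hat u(t)\bigr\|_2&\lesssim1
\quad\text{for } t\in I_n,\label{freq decay}\\
\bigl\|e^{\sigma|x|/\lambda_n}u(t_n)\bigr\|_2+\bigl\|e^{\sigma|y|/\mu_n}u(t_n)\bigr\|_2&\lesssim1.\label{space decay}
\end{align}
\end{theorem}

The proof has three steps.  We first show that the high frequencies are small on all of $[t_n,T_+)$.  This is a simple instance of a
long-time Strichartz estimate in the sense of Dodson \cite{D3}, and we obtain it from a recurrence, as in \cite{KTV,KV}.  Next, the
no-waste Duhamel formula expresses the high frequencies as an analytic function of the low ones.  Deducing analyticity in this way is
an idea of Hale and Raugel \cite{HR}, which was applied to unique continuation in \cite{JL}.  We combine it with the parameter
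trick of \cite{A}.  Finally, we convert decay in frequency into decay in space.

For $N>0$ and an interval $J$, define
$$
[v]_{N,J}:=\sup_{j\geq0}2^{-j/8}\|P_{>2^{-j}N}v\|_{U(J)}.
$$
Split $v$ into the pieces $v^0:=P_{>N/4}v$ and $v^j:=(P_{>2^{-j-2}N}-P_{>2^{-j-1}N})v$ for $j\geq1$, and put
$$
\mathcal N(v_1,v_2,v_3):=\sum_{\min(j_1,j_2,j_3)=0}P_{>N}\bigl(v_1^{j_1}\overline{v_2^{j_2}}v_3^{j_3}\bigr).
$$
A product of three pieces with positive indices has frequency $|\xi|\leq3N/4$.  Thus $\mathcal N(u,u,u)=P_{>N}F(u)$.

\begin{lemma}[Trilinear estimate]\label{L:tri}
With an absolute implicit constant,
$$
\|\mathcal N(v_1,v_2,v_3)\|_{L^{4/3}(J\times\R^2)}\lesssim[v_1]_{N,J}[v_2]_{N,J}[v_3]_{N,J}.
$$
\end{lemma}

\begin{proof}
We have $\|v^j\|_{U(J)}\lesssim2^{j/8}[v]_{N,J}$.  Let the three indices, in increasing order, be $0\leq j\leq k$.  Estimate the
product of the pieces with indices $0$ and $k$ in $L^2$, by Lemma~\ref{L:bilinear} (or by H\"older's inequality if $k=0$).  Estimate
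the remaining piece in $L^4$ by \eqref{strichartz}.  This produces the factor $2^{-k/2}2^{k/8}2^{j/8}$, which is summable over
$0\leq j\leq k$.
\end{proof}

\begin{lemma}[Long-time estimate]\label{L:long}
We have $\sup_n[u]_{R/\lambda_n,[t_n,T_+)}\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $c_0:=0$, and for $k\geq1$ define
$$
c_k(R):=\sup_{n\in\Z}\ \sup_{N\geq R/\lambda_n}\|P_{>N}u\|_{U([t_n,t_{n+k}])}.
$$
This quantity is non-decreasing in $k$ and non-increasing in $R$.  The $U$ norm is invariant under \eqref{scaling}, and
$P_{>N}\to0$ strongly on $L^2$ and on $L^{4/3}$ as $N\to\infty$.  Hence Lemma~\ref{L:frames}(i) shows that $c_1$ is bounded and
that $c_1(R)\to0$ as $R\to\infty$.  By dominated convergence,
$$
\omega(R):=\sum_{l\geq0}2^{-l/8}c_1(2^{-l}R)\to0\quad\text{as } R\to\infty.
$$

We split off the first interval and use $\lambda_{n+1}\geq2\lambda_n$.  This gives $c_k(R)\leq c_1(R)+c_{k-1}(2R)$.  By iteration,
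$$
c_k(2^{-j}R)\leq\sum_{l=0}^jc_1(2^{-l}R)+c_{k-1}(R)\quad\text{for all } j\geq0.
$$
Therefore, for all $n$ and all $N\geq R/\lambda_n$,
\begin{equation}\label{bracket}
[u]_{N,[t_n,t_{n+k}]}\leq\omega(R)+c_{k-1}(R).
\end{equation}
For such $N$, we also have $\|P_{>N}u(t)\|_2\leq c_1(R)\leq\omega(R)$ for all $t\geq t_n$, because the $\lambda_j$ increase.
Lemma~\ref{L:tri} now yields the recurrence
$$
c_k(R)\leq\omega(R)+C\bigl(\omega(R)+c_{k-1}(R)\bigr)^3.
$$
Once $27C\omega(R)^2\leq1$, induction gives $c_k(R)\leq2\omega(R)$ for all $k$.  Letting $k\to\infty$ in \eqref{bracket}, we obtain
$[u]_{R/\lambda_n,[t_n,T_+)}\leq3\omega(R)$.
\end{proof}

\begin{proof}[Proof of \eqref{freq decay}]
Fix $n$, and let $J=[t_n,T_+)$ and $N=R/\lambda_n$.  Let $Y$ be the Banach space of $v\in C(J;L^2)$ with finite norm
$$
\|v\|_Y:=\kappa\|v\|_{L^\infty_tL^2}+[v]_{N,J},
$$
where $0<\kappa\leq1$.  By Lemma~\ref{L:long}, we can make $\|u\|_Y$ smaller than any given absolute constant by taking $R$ large and
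$\kappa$ small.  These choices do not depend on $n$.  By Lemma~\ref{L:tri} and \eqref{strichartz}, the operator
$$
\cT_N(v_1,v_2,v_3)(t):=i\int_t^{T_+}e^{i(t-s)\Box}\mathcal N(v_1,v_2,v_3)(s)\,ds
$$
maps $Y^3$ to $Y$ with an absolute bound.

Since $\lambda_j\to\infty$, compactness gives $\|P_{>N}u(t_j)\|_2\to0$ as $j\to\infty$.  Letting $j\to\infty$ in the Duhamel formula
from time $t_j$, we obtain the no-waste formula
$$
u=w+\cT_N(u,u,u),\qquad w:=P_{\leq N}u.
$$
The translates $u^h:=u(t,x+h,y)$ and $w^h:=w(t,x+h,y)$, with $h\in\R$, satisfy the same equation, and $\|u^h\|_Y=\|u\|_Y$.

The operator $N^{-1}\partial_xP_{\leq N}$ is bounded on $L^2$ and on $L^{4/3}$ by an absolute constant $C$.  Hence
$w^h=\sum_kh^k\partial_x^kw/k!$ in $Y$, and with $\rho:=1/(CN)$,
$$
\sum_{k\geq0}\frac{\rho^k}{k!}\|\partial_x^kw\|_Y\lesssim\|u\|_Y.
$$
Lemma~\ref{L:fixed}(ii) produces a small power series solution for $|h|\leq\rho$.  By part (i) of that lemma, it coincides with
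$u^h$.  Thus $u^h=\sum_ku_kh^k$ with $\sum\rho^k\|u_k\|_Y\leq1$.  For each $t\in J$, the Taylor coefficients are
$u_k(t)=\partial_x^ku(t)/k!$.  Consequently,
$$
\bigl\|e^{\rho|\xi|}\hat u(t)\bigr\|_2\leq\sum_{k\geq0}\frac{\rho^k}{k!}\|\partial_x^ku(t)\|_2\leq\kappa^{-1}.
$$
As $\rho=\lambda_n/(CR)$, this bounds the first term in \eqref{freq decay}.  To bound the second, apply this result to the solution
$u^*$ from \eqref{star} and use $\mu_{n+1}\sim\mu_n$.  In terms of $u$, this amounts to using the no-waste formula toward the past.
\end{proof}

\begin{proof}[Proof of \eqref{space decay}]
For a bounded weight $\phi(t,x)$ that is smooth in $x$ and locally Lipschitz in $t$, with locally uniform bounds on its first
derivatives, we have
\begin{equation}\label{local mass}
\frac d{dt}\iint\phi\,|u|^2\,dx\,dy=\iint(\phi_t+\eta\phi_x)\,|\mathcal F_yu|^2\,dx\,d\eta.
\end{equation}
The nonlinearity does not contribute, because $\bar uF(u)$ is real.  To justify \eqref{local mass}, mollify in space and pass to the
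limit, using that $u\in L^4$ and $\partial_yu\in L^\infty_tL^2$ on compact time intervals.

Let $\mu(t):=\mu_j$ for $t_j\leq t<t_{j+1}$.  By Lemma~\ref{L:frames}(ii) and \eqref{cascade},
\begin{equation}\label{travel}
\int_{T_-}^{t_n}\frac{dt}{\mu(t)}\lesssim\sum_{j<n}\lambda_j\leq\lambda_n.
\end{equation}
Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.  Given $R\geq1$, take
$$
\phi(t,x):=\chi\Bigl(\frac{x-a(t)}{\lambda_n}\Bigr),\qquad a(t):=\lambda_n+R\int_{T_-}^t\frac{ds}{\mu(s)}.
$$
Then $\phi_t+\eta\phi_x=\lambda_n^{-1}(\eta-R/\mu(t))\chi'$.  By \eqref{freq decay}, the right-hand side of \eqref{local mass} is at
most
$$
\frac C{\lambda_n}\iint_{\eta>R/\mu(t)}\eta\,|\hat u(t)|^2\,d\xi\,d\eta\lesssim\frac{e^{-\sigma R}}{\lambda_n\mu(t)}.
$$
At time $t_j$, the weighted mass is at most $m(t_j,\lambda_n)^2$.  This tends to zero as $j\to-\infty$, because $\lambda_j\to0$.
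Integrating up to $t_n$ and using \eqref{travel}, we find that $m(t_n,CR\lambda_n)^2\lesssim e^{-\sigma R}$ for all $R\geq1$.

The region $\{x<0\}$ is handled by the first reflection in \eqref{reflections}, and the variable $y$ is handled by \eqref{star}.
After decreasing $\sigma$, we obtain \eqref{space decay}.
\end{proof}

\section{Propagation of smallness}\label{S:small}

We now bound the tail of $u(t_n)$ in terms of its own tail much farther out and a tail at an earlier time.  For integers $j<n<k$, put
$$
\Gamma_{j,n,k}:=\frac{t_k-t_j}{t_n-t_j}\Bigl(1+\frac{t_k-t_n}{\lambda_k\mu_k}\Bigr).
$$

\begin{proposition}[Propagation of smallness]\label{P:small}
There are $\theta\in(0,1)$ and $R_0,C,c>0$ such that, for all $j<n$ and all $r\geq R_0\lambda_{n+1}$,
\begin{equation}\label{three}
m(t_n,2r)\leq C\bigl[m(t_j,r)+m(t_n,c\Gamma r)\bigr]^\theta,
\end{equation}
where $\Gamma:=\inf\{\Gamma_{j,n,k}:k>n\text{ and }\lambda_k\geq cr\}$.
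\end{proposition}

\begin{proof}
Choose $R_0$ so that $m(t_l,R_0\lambda_l)\leq\eps_0$ for all $l\in\Z$.  Let
$$
A(t):=r\Bigl(1+\frac{t-t_j}{t_n-t_j}\Bigr),\quad\text{so that}\quad A(t_j)=r\quad\text{and}\quad A(t_n)=2r.
$$
Call $k>n$ \emph{admissible} if $A(t_k)\geq R_0\lambda_k$.  By hypothesis, $n+1$ is admissible.  For admissible $k$, let
$$
B_k(t):=\lambda_k+\frac{t_k-t}{\mu_k}.
$$
We claim that there is $0<\rho\leq1$, independent of $j,n,k$, and $r$, such that
\begin{equation}\label{three k}
m(t_n,2r)\lesssim\bigl[m(t_j,r)+m(t_n,\tfrac\rho2B_k(t_n))\bigr]^\theta.
\end{equation}

To prove this, we work on $J=[t_j,t_k]$, where $B_k>0$, and consider the family
$$
v(h):=\one u_{A+hB_k},\qquad h\geq0.
$$
Let $f_1(h)$ and $f_2(h)$ be the values of $v(h)$ at the times $t_j$ and $t_k$.  Then
$$
\|f_1(h)\|_2\leq m(t_j,r)\leq\eps_0\quad\text{and}\quad\|f_2(h)\|_2\leq m(t_k,R_0\lambda_k)\leq\eps_0.
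$$
By Proposition~\ref{P:half}, $\|v(h)\|_{X(J)}\leq\delta_0$ and
\begin{equation}\label{v eq}
v(h)=\cL_1f_1(h)+\cL_2f_2(h)+\cT(v(h),v(h),v(h)).
\end{equation}

The function $f_2$ is analytic in $h$.  Indeed, let $D:=\lambda_k\partial_x+iy/\mu_k$, so that
$e^{hD}f=e^{ihy/\mu_k}f(x+h\lambda_k,y)$.  Let $W$ be the unitary operator $Wf:=e^{-iA'y}f(x+A(t_k),y)$, where $A'$ is the slope of
$A$.  Then
$$
f_2(h)=\one We^{hD}u(t_k).
$$
After a Fourier transform in $x$, the operator $D$ becomes multiplication by $i(\lambda_k\xi+y/\mu_k)$.  By
Theorem~\ref{T:analytic}, $\|D^lu(t_k)\|_2\lesssim(2/\sigma)^l\,l!$ for all $l\geq0$, uniformly in $k$.  Hence
$f_2(h)=\sum_lf_{2,l}h^l$, where $\|f_{2,0}\|_2\leq\eps_0$ and $\|f_{2,l}\|_2\lesssim(2/\sigma)^l$.  We fix $\rho\leq1$ so small
that
$$
\sum_{l\geq0}\|\cL_2f_{2,l}\|_{X(J)}\,\rho^l\leq2C_0\eps_0\leq\delta_0.
$$

By Lemma~\ref{L:fixed}(ii), there is a series $\tilde v(h)=\sum_l\tilde v_lh^l$ with
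$\sum\|\tilde v_l\|_{X(J)}\rho^l\leq2\delta_0\leq1$ that solves \eqref{v eq} with the term $\cL_1f_1(h)$ deleted.  By
Lemma~\ref{L:fixed}(i),
\begin{equation}\label{approx}
\|v(h)-\tilde v(h)\|_{X(J)}\leq2C_0\,m(t_j,r)\quad\text{for } 0\leq h\leq\rho.
\end{equation}
The $L^2$-valued function $\Phi(h):=\sum_l\tilde v_l(t_n)h^l$ is holomorphic in the disc $\{h\in\C:|h|<\rho\}$.  It is continuous up
to the boundary and has norm at most $1$.  On the segment $\rho/2\leq h\leq\rho$, \eqref{approx} gives
$$
\|\Phi(h)\|_2\leq2C_0\,m(t_j,r)+m(t_n,\tfrac\rho2B_k(t_n))=:\eps.
$$
Since $\log\|\Phi\|_2$ is subharmonic, the two-constants theorem yields $\|\Phi(0)\|_2\leq\eps^\theta$.  Here $\theta\in(0,1)$ is the
harmonic measure of the slit $[\frac12,1]$, seen from the origin, in the slit unit disc.  Using \eqref{approx} at $h=0$ and
$m(t_j,r)\leq1$, we obtain \eqref{three k}.

It remains to choose $k$.  Suppose that there is a largest admissible $k$.  As $k+1$ is not admissible and
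$\lambda_{k+1}\sim\lambda_k$, there is $c_1>0$, depending only on $u$ and its frame, such that
$$
\lambda_k\geq c_1A(t_{k+1})\geq c_1r\,\frac{t_k-t_j}{t_n-t_j}\geq c_1r.
$$
Put $c:=c_1\rho/2$.  Then $\lambda_k\geq cr$, and
$$
\tfrac\rho2B_k(t_n)=\tfrac\rho2\lambda_k\Bigl(1+\frac{t_k-t_n}{\lambda_k\mu_k}\Bigr)\geq cr\,\Gamma_{j,n,k}\geq c\Gamma r.
$$
If instead there are infinitely many admissible $k$, then $\frac\rho2B_k(t_n)\geq c\Gamma r$ for all large $k$, because
$B_k(t_n)\geq\lambda_k\to\infty$.  In both cases, \eqref{three k} implies \eqref{three}.
\end{proof}

In the remaining two sections, $\theta$ is as in Proposition~\ref{P:small} and $\Lambda:=2/\theta$.  We will also use the following
consequence of \eqref{freq decay}.  The map $x\mapsto u(t_0,x,\cdot)\in L^2(\R)$ is real-analytic, and so
\begin{equation}\label{nonvanishing}
m(t_0,r)>0\quad\text{for every } r\in\R.
\end{equation}

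\section{The finite-time blowup solution}\label{S:finite}

\begin{theorem}[Absence of finite-time blowup]\label{T:no finite}
No almost periodic solution obeys \eqref{cascade} and scenario I of Theorem~\ref{T:enemies}.
\end{theorem}

\begin{proof}
Suppose that $u$ is such a solution, and apply Proposition~\ref{P:small} with $n=0$.  For all $j<0<k$,
$$
\Gamma_{j,0,k}\geq\frac{t_k-T_-}{t_0-T_-}\Bigl(1+\frac{t_k-t_0}{\lambda_k\mu_k}\Bigr).
$$
The right-hand side does not depend on $j$, and it tends to infinity with $k$.  Indeed, if $T_+=\infty$, then the first factor is
unbounded.  If $T_+<\infty$, then $\lambda_k\mu_k\sim|I_k|\to0$, and the second factor is unbounded.

The condition $\lambda_k\geq cr$ forces $k\to\infty$ as $r\to\infty$.  Hence there is $r_0$ such that $c\Gamma\geq2\Lambda$ for all
$r\geq r_0$ and all $j<0$.  Now let $j\to-\infty$ in \eqref{three}.  As $\lambda_j\to0$, we have $m(t_j,r)\to0$, and therefore
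$$
m(t_0,2r)\leq C\,m(t_0,2\Lambda r)^\theta\quad\text{for all large } r.
$$
By \eqref{space decay}, $m(t_0,r)$ decays exponentially.  Lemma~\ref{L:iteration} then shows that it vanishes for large $r$,
contradicting \eqref{nonvanishing}.
\end{proof}

\section{The global cascade}\label{S:global}

In the second scenario we cannot send $j$ to $-\infty$ without losing the gain in $\Gamma$.  Instead, we iterate over all times at
once.

\begin{theorem}[Absence of global cascades]\label{T:no global}
No almost periodic solution obeys \eqref{cascade} and scenario II of Theorem~\ref{T:enemies}.
\end{theorem}

\begin{proof}
Suppose that $u$ is such a solution, and define
$$
\varphi(R):=\sup_{n\in\Z}m(t_n,R\lambda_n).
$$
By \eqref{space decay}, $\varphi(R)\lesssim e^{-\sigma R}$.  Fix an integer $p$ with $2^p\geq2\Lambda$.  We apply
Proposition~\ref{P:small} with $j=n-p$ and $r=R\lambda_n$.  As $\lambda_{n+1}\sim\lambda_n$, this is permitted for all $n$ once $R$ is
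large.  By \eqref{cascade}, $\lambda_n\geq2^p\lambda_j$, and so
$$
m(t_j,r)\leq\varphi(2\Lambda R).
$$

By Lemma~\ref{L:frames}(ii), $t_n-t_j\leq C(p)\lambda_n\mu_n$.  Hence
$$
\Gamma_{j,n,k}\geq\frac{t_k-t_n}{C(p)\lambda_n\mu_n}.
$$
In scenario II, this tends to infinity as $k-n\to\infty$, uniformly in $n$.  Since $\lambda_{l+1}\lesssim\lambda_l$ for all $l$, the
condition $\lambda_k\geq cR\lambda_n$ forces $k-n\to\infty$ as $R\to\infty$, again uniformly in $n$.  Thus $c\Gamma\geq2\Lambda$ for
all $n$ once $R$ is large.  Taking the supremum over $n$ in \eqref{three}, we obtain
$$
\varphi(2R)\leq C\bigl[2\varphi(2\Lambda R)\bigr]^\theta\quad\text{for all large } R.
$$
By Lemma~\ref{L:iteration}, $\varphi(R)=0$ for large $R$.  This contradicts \eqref{nonvanishing}.
\end{proof}

Theorems~\ref{T:no finite} and~\ref{T:no global} exclude both scenarios of Theorem~\ref{T:enemies}.  This completes the proof of
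Theorem~\ref{T:main}.

\end{document}
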